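\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dL}{|\partial\Lambda|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp semiclassical asymptotics on rough sets]{Sharp Semiclassical Asymptotics for the Fractional Laplacian on Sets of Finite Perimeter}
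\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of $(-\Delta)^s$, $0<s\le1$, on a subset of $\R^d$. We prove two-term asymptotics for the Riesz means of every positive order, and a remainder estimate of surface order for the counting function. For $s\le1/2$ these results hold precisely for sets of finite perimeter. For $s>1/2$ finite perimeter is not enough, and we prove them when the perimeter equals the inner Minkowski content, in particular for Lipschitz domains. For the Dirichlet Laplacian this removes the logarithm from Courant's remainder estimate in every dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Let $d\ge2$, $0<s\le1$, and let $\Omega\subset\R^d$ be a Borel set of finite measure. The fractional Laplacian on $\Omega$ is defined by the quadratic form $\int|\xi|^{2s}|\hat u(\xi)|^2d\xi$ on
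$$
\cH^s(\Omega)=\{u\in H^s(\R^d):\ u=0\text{ a.e. in }\Omega^c\}\,,
$$
as a self-adjoint operator in the $L^2$-closure of this space. For a Lipschitz domain it generates the killed $2s$-stable process, and for $s=1$ it is then the Dirichlet Laplacian. Its spectrum consists of eigenvalues $\lambda_n$. We put $H_\Omega=(-h^2\Delta)^s-1$ and study, as $h\to0+$, the Riesz means
$$
\tr(H_\Omega)_-^\gamma=\sum_n(1-h^{2s}\lambda_n)_+^\gamma\,,\qquad\gamma\ge0\,.
$$
For $\gamma=0$ this denotes the number of eigenvalues $\lambda_n<h^{-2s}$.

For $s<1$, Frank and Geisinger \cite{FG} proved a two-term expansion when $\gamma=1$ and $\Omega$ is a bounded $C^{1,\alpha}$ domain. For the heat trace, which involves much more averaging, two terms are known on Lipschitz domains by work of Ba\~nuelos, Kulczycki and Siudeja \cite{BK,BKS}. Ivrii \cite{Iv} treated $\gamma=0$ on $C^\infty$ domains. He obtained the remainder $O(h^{1-d})$, and a second term if the periodic billiard trajectories form a null set.

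For $s=1$, Frank and Larson \cite{FL1,FL2} proved two-term asymptotics on Lipschitz domains for all $\gamma>0$. For $\gamma=0$ the classical bound on the remainder is Courant's $O(h^{1-d}\ln h^{-1})$; see \cite{Co,NS}. The logarithm was removed by Seeley \cite{Se} for smooth boundaries, and by Bronstein and Ivrii \cite{BI} under a Dini condition on the normal. For simply connected planar domains, Tang and Wang have recently announced P\'olya's inequality. Building on their work, Baur \cite{Ba} expressed the remainder for rectifiable Jordan domains as a sum of eigenphases of a unitary operator. These last arguments are two-dimensional. As far as we know, the bound $O(h^{1-d})$ for general Lipschitz domains in $\R^d$ has been open for every $s$, including $s=1$.

In this paper we prove that bound, together with two-term asymptotics for all $\gamma>0$, on a class of sets much larger than the Lipschitz class. For $s\le1/2$ the class is the largest possible one. We do \emph{not} obtain a second term for $\gamma=0$. For $s=1$ this would be Weyl's conjecture, which is open even for smooth domains.

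\subsection{Main results}

We write $\Per(\Omega)$ for the perimeter in the sense of De Giorgi, $\partial^*\Omega$ for the reduced boundary, and, for open $\Omega$,
$$
\Omega_{<r}=\{x\in\Omega:\ \dist(x,\Omega^c)<r\}\,.
$$
For $s>1/2$ we shall use the condition
\begin{equation}\label{eq:M}
\Omega\text{ is open}\qquad\text{and}\qquad\lim_{r\to0+}r^{-1}|\Omega_{<r}|=\Per(\Omega)<\infty\,.
\end{equation}
It holds if $\Omega$ is bounded and open, $\partial\Omega$ is contained in a Lipschitz image of a bounded subset of $\R^{d-1}$, and $\partial\Omega\setminus\partial^*\Omega$ has $(d-1)$-dimensional measure zero; see \cite{ACV} and the remarks in \cite[Section 3]{CLL}. This includes all bounded Lipschitz domains and allows for cusps.

Let $p_t$ be the convolution kernel of $e^{-t(-\Delta)^s}$ on $\R^d$. We define
\begin{align}
L^{(1)}_\gamma&=\int_{|\xi|<1}(1-|\xi|^{2s})^\gamma\frac{d\xi}{(2\pi)^d}\,,\qquad
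L^{(2)}_\gamma=\frac{\Gamma(\gamma+1)}{\Gamma(\gamma+1+\frac{d-1}{2s})}\,\kappa_{s,d}\,,\notag\\
\kappa_{s,d}&=\frac14\int_0^1\int_{\R^d}|x_1|\,p_t(x)\,p_{1-t}(x)\,dx\,\frac{dt}{t(1-t)}\,.\label{eq:kappa}
\end{align}

\begin{theorem}\label{thm:main}
Let $0<s\le1$ and let $\Omega$ have finite measure and finite perimeter. If $s>1/2$, assume also \eqref{eq:M}. Then, as $h\to0+$,
\begin{equation}\label{eq:main}
\tr(H_\Omega)_-^\gamma=L^{(1)}_\gamma|\Omega|\,h^{-d}-L^{(2)}_\gamma\Per(\Omega)\,h^{1-d}+o(h^{1-d})\qquad\text{for every }\gamma>0\,,
\end{equation}
and
\begin{equation}\label{eq:main0}
\tr(H_\Omega)_-^0=L^{(1)}_0|\Omega|\,h^{-d}+O(h^{1-d})\,.
\end{equation}
\end{theorem}

Taking $\Omega$ to be a ball, we see that \eqref{eq:kappa} evaluates the surface coefficients of \cite{FG,BK} in terms of the free heat kernel. For $s=1$ it gives the familiar value $\frac14(4\pi)^{-(d-1)/2}$. Theorem \ref{thm:main} does not contain the power-type error bounds that \cite{FG} provides for $C^{1,\alpha}$ domains; see, however, Remark \ref{rem:rate}.

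Behind Theorem \ref{thm:main} is a non-asymptotic estimate which needs no assumption on $\Omega$. Put
$$
R_\gamma(h)=L^{(1)}_\gamma|\Omega|\,h^{-d}-\tr(H_\Omega)_-^\gamma\,.
$$
We measure the boundary at scale $h$ by a kind of capacity,
\begin{align*}
\cB_\Omega(h)&=h^{-d}\inf\{\cE_h[\psi]:\ \psi\in\cH^s(\Omega),\ 0\le\psi\le1\}\,,\\
\cE_h[\psi]&=\int_\Omega(1-\psi)\,dx+\int_{\R^d}\min\{|h\xi|^2,|h\xi|^{2s}\}\,|\hat\psi(\xi)|^2d\xi\,.
\end{align*}

\begin{theorem}\label{thm:bound}
There is a constant $C$, depending only on $s$ and $d$, such that for every $\Omega$ of finite measure, every $h>0$ and every $\gamma\ge0$,
$$
|R_\gamma(h)|\le C\,\cB_\Omega(h)\qquad\text{and}\qquad\cB_\Omega(h)\le C\,R_1(h)\,.
$$
\end{theorem}

Thus $\cB_\Omega(h)$ is, up to constants, the exact size of the remainder for the sum of the eigenvalues, and the remainder for the counting function is never larger.

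\begin{corollary}\label{cor:geom}
For all $h>0$ and $\gamma\ge0$,
$$
|R_\gamma(h)|\le C\cB_\Omega(h)\le C'
\begin{cases}
\Per(\Omega)\,h^{1-d}&\text{if }s\le1/2\,,\\
|\Omega_{<h}|\,h^{-d}&\text{if }\Omega\text{ is open}\,,
\end{cases}
$$
with $C'$ depending only on $s$ and $d$. The bound $|R_\gamma(h)|\le C'|\Omega_{<h}|h^{-d}$ also holds for the Dirichlet Laplacian with form domain $H^1_0(\Omega)$.
\end{corollary}

Finite perimeter is necessary in Theorem \ref{thm:main}, and the threshold $s=1/2$ is sharp.

\begin{proposition}\label{pro:sharp}
{\rm(a)} If $R_\gamma(h)=O(h^{1-d})$ as $h\to0+$ for some $\gamma\ge0$, then $\Per(\Omega)<\infty$.

{\rm(b)} If $s>1/2$, there is a bounded open set of finite perimeter for which $R_\gamma(h)=O(h^{-d+\epsilon})$ fails for every $\gamma\ge0$ and every $\epsilon>0$.
\end{proposition}

\subsection{Strategy of the proof}

The usual approach localizes in space, at a scale given by the distance to the boundary. For $\gamma=0$ each dyadic scale then contributes an error of surface order, which is the origin of the logarithm. We localize in momentum instead. This is done for a model problem on the lattice, from which Theorem \ref{thm:bound} follows by the variational principle.

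Let $\T^d=(\R/2\pi\Z)^d$ carry its normalized measure. A function $a$ on $\T^d$ is identified with the corresponding convolution operator on $\ell^2(\Z^d)$. For a finite set $\Lambda\subset\Z^d$, let $a_\Lambda$ be the compression of $a$ to $\ell^2(\Lambda)$, and let $\dL$ be the number of nearest neighbor bonds joining $\Lambda$ to its complement. The number of negative eigenvalues is denoted by $n_-$.

\begin{proposition}\label{pro:lattice}
Let $b\in C^\infty(\T^d)$ be real with $|b|+|\nabla b|>0$. There is a constant $C_b$ such that for all finite $\Lambda\subset\Z^d$ and all $w:\Lambda\to\R$,
$$
\bigl|n_-(b_\Lambda+w)-|\Lambda|\,|\{b<0\}|\bigr|\le C_b\bigl(\dL+\|w\|_1\bigr)\,.
$$
\end{proposition}

To prove this we view $\pi n_-$ as the argument of a determinant and add an absorbing term $i\alpha(\xi)$ to $b$. Suppose that all waves which are not absorbed travel in roughly the same direction. Then an imaginary gauge transformation, in the spirit of Combes and Thomas \cite{CT}, makes the symbol invertible without changing the determinant. A rotation of two copies of the system reduces the general case to finitely many cases of this kind. The idea of looking for an exactly computable determinant was suggested by the planar results in \cite{Ba}.

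The second term is identified from the heat trace. Let
$$
D_\Omega(h)=p_1(0)|\Omega|h^{-d}-\sum_ne^{-h^{2s}\lambda_n}\,.
$$

\begin{proposition}\label{pro:heat}
Under the assumptions of Theorem \ref{thm:main}, $h^{d-1}D_\Omega(h)\to\kappa_{s,d}\Per(\Omega)$ as $h\to0+$.
\end{proposition}

We record some elementary relations for later use. For $\gamma>0$ and $\gamma\ge0$, respectively,
\begin{align}
R_\gamma(h)&=\gamma\int_0^1(1-\mu)^{\gamma-1}R_0(h\mu^{-1/2s})\,d\mu\,,\label{eq:AL}\\
D_\Omega(h)&=\frac1{\Gamma(\gamma+1)}\int_0^\infty\mu^\gamma e^{-\mu}R_\gamma(h\mu^{-1/2s})\,d\mu\,.\label{eq:Laplace}
\end{align}
For $h\le h'$ we have $\cE_h\le\cE_{h'}\le(h'/h)^2\cE_h$. Since $d\ge2$, this gives
\begin{equation}\label{eq:mono}
\cB_\Omega(h')\le\cB_\Omega(h)\le(h'/h)^d\,\cB_\Omega(h')\,.
\end{equation}
Theorem \ref{thm:bound}, \eqref{eq:mono} and \eqref{eq:Laplace} with $\gamma=1$ imply
\begin{equation}\label{eq:DB}
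C^{-1}\cB_\Omega(h)\le D_\Omega(h)\le C\,\cB_\Omega(h)\,.
\end{equation}

The main theorem now follows by a Tauberian argument. The principle that an order-sharp bound can be combined with asymptotics for a smoother mean is taken from \cite{FL2}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:geom}, $h^{d-1}R_0(h)$ is bounded on $(0,\infty)$. This proves \eqref{eq:main0}. Put $q=(d-1)/2s$ and define $r_h$ by
$$
h^{d-1}R_0(h\mu^{-1/2s})=\mu^qr_h(\mu)\,.
$$
The family $(r_h)$ is bounded in $L^\infty(0,\infty)$. By \eqref{eq:Laplace} and Proposition \ref{pro:heat}, for every $t>0$,
$$
t\int_0^\infty e^{-t\mu}\mu^qr_h(\mu)\,d\mu=h^{d-1}D_\Omega(t^{1/2s}h)\to\kappa_{s,d}\Per(\Omega)\,t^{-q}\,.
$$
The Laplace transform is injective, so every weak-$*$ limit point of $(r_h)$ is the constant $\kappa_{s,d}\Per(\Omega)/\Gamma(q+1)$. Hence $r_h$ converges weakly-$*$ to this constant. We test with the integrable function $\gamma(1-\mu)^{\gamma-1}\mu^q1_{(0,1)}(\mu)$ and obtain \eqref{eq:main} from \eqref{eq:AL}.
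\end{proof}

Proposition \ref{pro:lattice} is proved in Section \ref{sec:lattice}, Theorem \ref{thm:bound} and Corollary \ref{cor:geom} in Section \ref{sec:cont}, Proposition \ref{pro:heat} in Section \ref{sec:heat}, and Proposition \ref{pro:sharp} in Section \ref{sec:disc}.

\subsection*{Notation}
For an operator $A$ we put $\re A=(A+A^*)/2$ and $\im A=(A-A^*)/2i$. Its operator, trace and Hilbert--Schmidt norms are $\|A\|$, $\|A\|_1$ and $\|A\|_2$.

\section{Asymptotics on the lattice}\label{sec:lattice}

In this section $P$ is the projection onto $\ell^2(\Lambda)$, where $\Lambda\ne\emptyset$, and $Q=1-P$. We consider symbols
\begin{equation}\label{eq:a}
a=b+i\alpha+i\eta\,,\qquad0\le\alpha\in C^\infty(\T^d)\,,\quad0<\eta\le1\,.
\end{equation}
Constants may depend on $b$ and on $\alpha$ and similar fixed symbols. They never depend on $\eta$, $\Lambda$ or $w$.

\subsection{The argument of a determinant}

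Call a matrix $A$ \emph{dissipative} if $\im A>0$. Its eigenvalues then have arguments in $(0,\pi)$, and we let $\Theta(A)$ be the sum of these arguments. This is a continuous branch of $\arg\det A$.

\begin{lemma}\label{lem:theta}
Let $A$ be dissipative.
\begin{enumerate}
\item[(a)] $\Theta(M^*AM)=\Theta(A)$ for invertible $M$, and $\Theta(A+Y)\le\Theta(A)$ for $Y\ge0$.
\item[(b)] Compressing $A$ to a subspace of codimension $k$ decreases $\Theta$ by an amount in $[0,\pi k]$. Hence $|\Theta(A)-\Theta(A')|\le\pi\operatorname{rank}(A-A')$ for dissipative $A'$.
\item[(c)] $n_-(\re A)\le\frac2\pi\Theta(A)$. If $\re A\ge\frac12$, then $\Theta(A)\le2\tr\im A$.
\item[(d)] If $Y\ge0$, then $\Theta(A+iY)=\frac1\pi\int_\R\Theta(A+\tau Y)\frac{d\tau}{1+\tau^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $\det(M^*AM)=|\det M|^2\det A$ and the invertible matrices form a connected set. Choosing $M$ such that $M^*(\im A)M=1$ and $M^*(\re A)M$ is diagonal, we obtain
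$$
\Theta(A)=\int_\R n_-(\re A+\tau\im A)\,\frac{d\tau}{1+\tau^2}\,,
$$
which is a matrix version of Pushnitski's formula \cite{Pu}. By the min-max principle it implies the rest of (a), part (b), and the first claim in (c). The second claim in (c) follows from $\arg\lambda\le\im\lambda/\re\lambda$. Part (d) is Poisson's formula for the bounded harmonic function $z\mapsto\Theta(A+zY)$ in the upper half-plane.
\end{proof}

\subsection{Stability under perturbations}

We begin with a weak-type bound for the inverse of $a$. Its proof contains a version of Matsaev's theorem on Volterra operators \cite{GK}.

\begin{lemma}\label{lem:weak}
Let $a$ be as in \eqref{eq:a}, let $0\le W\in\ell^1(\Z^d)$, and put $K_0=W^{1/2}a^{-1}W^{1/2}$. Then $\|\im K_0\|_1\le C\|W\|_1$, and for each $t>0$ at most $C\|W\|_1/t$ singular values of $K_0$ exceed $t$.
\end{lemma}

\begin{proof}
By approximation we may assume that $W$ has finite support. By Ky Fan's inequalities it suffices to prove the two bounds for each term in a finite decomposition of $1/a$. For a symbol $r$ we have
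$$
\|W^{1/2}rW^{1/2}\|_1\le\|W\|_1\|r\|_{L^1}\,,
$$
since this operator is an integral of rank one operators. So terms which are bounded in $L^1$, uniformly in $\eta$, are harmless.

Using a partition of unity, we are left with terms $\chi/a$ of the following kind. The smooth function $\chi\ge0$ is supported in a small box in which, after permuting and reflecting the coordinates, $\partial_1b\ge c>0$ and $\{b=0\}$ is a graph $\xi_1=f(\xi')$. Put $y=\xi_1-f(\xi')$, let a subscript $0$ denote the value at $(f(\xi'),\xi')$, and set
$$
v=(\partial_1b)_0\,,\qquad\tilde a=vy+i(\alpha_0+\eta)\,.
$$
Since $\alpha\ge0$ is smooth, $|\nabla\alpha|\le C\sqrt\alpha$. Therefore $|a-\tilde a|\le C(\sqrt{\alpha_0}\,|y|+y^2)$. Moreover $|a|,|\tilde a|\ge c|y|$ and $\alpha_0\le|\tilde a|$. It follows that $|\chi/a-\chi_0/\tilde a|\le C|y|^{-1/2}$ in the box. Hence, up to a term bounded in $L^1(\T^d)$, the symbol $\chi/a$ equals
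$$
g=\frac{\chi_0}{2v}\cot\frac{\tilde a}{2v}=-\frac{i\chi_0}{2v}\Bigl(1+2\sum_{k\ge1}e^{ik\tilde a/v}\Bigr)\,,
$$
extended by zero where $\chi_0$ is not defined.

We have $\im g\le0$ and $\int|\im g|\le C$. So $K=W^{1/2}gW^{1/2}$ satisfies $\|\im K\|_1\le C\|W\|_1$. The series contains only non-negative powers of $e^{i\xi_1}$. Thus $K$ is block triangular with respect to the coordinate $x_1$, and its diagonal blocks are anti-Hermitian. Its eigenvalues are therefore of the form $-i\mu_j$, with $\mu_j\ge0$ and $\sum\mu_j=\|\im K\|_1$. Apply Lemma \ref{lem:theta}(c) to $t-K+i\epsilon$ and to $t+K^*+i\epsilon$, and let $\epsilon\to0$. This gives
$$
n_-(t\mp\re K)\le\frac2\pi\sum_j\arctan\frac{\mu_j}t\le\frac{C\|W\|_1}t\,,
$$
and the lemma follows.
\end{proof}

Next we introduce a weight which is concentrated near the boundary. Let $\delta(x)\ge1$ be the $\ell^1$-distance from $x$ to whichever of $\Lambda$, $\Lambda^c$ does not contain $x$, and put $\rho=\delta^{-d-2}$. Since $\#\{\delta\le r\}\le Cr^d\dL$,
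\begin{equation}\label{eq:rho}
\|\rho\|_1\le C\dL\,.
\end{equation}
We always have $|\delta(x)-\delta(y)|\le|x-y|_1$. If $x\in\Lambda$ and $y\notin\Lambda$, then $\delta(x),\delta(y)\le|x-y|_1$. The Fourier coefficients of a smooth symbol $m$ decay rapidly, so Schur's test gives
\begin{equation}\label{eq:schur}
\|\rho\,m\,\rho^{-1}\|+\|\rho^{-1}m\,\rho\|+\|\rho^{-1}QmP\rho^{-1}\|\le C_m\,.
\end{equation}

\begin{lemma}\label{lem:stab}
For $a$ as in \eqref{eq:a} and $w:\Lambda\to\R$,
$$
|\Theta(a_\Lambda+w)-\Theta(a_\Lambda)|\le C\Bigl(\dL+\sum_{x\in\Lambda}\min\{1,|w(x)|\}\Bigr)\,.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:theta}(b) we may assume $|w|\le1$. Put $n=\dL+\|w\|_1$, $W=|w|+\rho$ and $A=a_\Lambda$. Let $K=W^{1/2}A^{-1}W^{1/2}$ on $\ell^2(\Lambda)$. Since $\det(A+tW)=\det A\det(1+tK)$, continuity in $t$ shows that
$$
\Theta(A-W)-\Theta(A)=\Theta(1-K)\,,\qquad\Theta(A)-\Theta(A+W)=\Theta(1+K^*)\,.
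$$
By Lemma \ref{lem:theta}(a) it suffices to bound these two quantities by $Cn$.

Extend $A^{-1}$ and $K$ by zero to $\ell^2(\Z^d)$. From $aA^{-1}=P+QaPA^{-1}$ we get
$$
K=K_0P+K_0VK\,,\qquad V=W^{-1/2}QaPW^{-1/2}\,,
$$
with $K_0$ as in Lemma \ref{lem:weak}. By \eqref{eq:rho} and \eqref{eq:schur}, $\|V\|\le C_0$ and $\|V\|_1\le Cn$. Lemma \ref{lem:weak} provides an orthogonal projection $\Pi$ of corank at most $Cn$ such that $K_1=\Pi K_0\Pi$ satisfies
$$
\|K_1\|\le\min\{1/4,1/(2C_0)\}\,,\qquad\|\im K_1\|_1\le Cn\,.
$$
Put $K_2=(1-K_1V)^{-1}K_1=K_1+K_1VK_2$. Then $\|K_2\|\le1/2$ and $\|\im K_2\|_1\le Cn$. The identity
$$
(1-K_1V)K=K_1P+(K_0-K_1)(P+VK)
$$
shows that $K-K_2P$ has rank at most $Cn$. So there is a subspace of $\ell^2(\Lambda)$, of codimension at most $Cn$, on which the compressions of $1-K$ and $1+K^*$ have real part at least $1/2$ and imaginary part of trace at most $Cn$. Now apply Lemma \ref{lem:theta}(b) and (c).
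\end{proof}

\subsection{Symbols which propagate in one direction}

For a smooth symbol $a$ with $\im a>0$ put
$$
\Psi(a)=\Theta(a_\Lambda)-|\Lambda|\int_{\T^d}\arg a\,,
$$
and abbreviate $F(\alpha)=\Psi(b+i\alpha+i\eta)$. Our aim is to bound $F(0)$.

\begin{lemma}\label{lem:chiral}
Let $X=e\cdot\nabla+e_0$ with constant $e\in\R^d$ and $e_0\in\R$. If $Xb>0$ on $\{\alpha=0\}$, then $|F(\alpha)|\le C\dL$.
\end{lemma}

\begin{proof}
The derivative of $\Psi$ at $a$ in the direction $f$ is $\im J(a,f)$, where
$$
J(a,f)=\tr(a_\Lambda^{-1}f_\Lambda)-|\Lambda|\int f/a=\tr\bigl(a_\Lambda^{-1}PaQ(f/a)P\bigr)\,.
$$
The second expression follows from $f_\Lambda=a_\Lambda(f/a)_\Lambda+PaQ(f/a)P$. For $z\in\Z^d$, at most $|z|_1\dL$ points $x\in\Lambda$ satisfy $x+z\notin\Lambda$. Hence $\|QmP\|_2^2\le C\dL\|m\|_{C^1}^2$ for any symbol $m$, and
\begin{equation}\label{eq:J}
|J(a,f)|\le C\dL\,(\min\im a)^{-1}\|a\|_{C^1}\|f/a\|_{C^1}\,.
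\end{equation}
Furthermore,
\begin{equation}\label{eq:gauge}
J(a,Xa)=0\,.
\end{equation}
Indeed, $J(a,a)=0$ is obvious. Also $J(a,\partial_ja)=0$, because $(\partial_ja)_\Lambda=-i[x_j,a_\Lambda]$ and $\log a$ is a smooth function on $\T^d$.

Now let $a$ be given by \eqref{eq:a} and put $a_t=\sum_{k=0}^3\frac{(it)^k}{k!}X^ka$. The assumption and compactness yield $c,t_0>0$ such that
$$
\im a_t=\eta+\alpha+tXb+O(t^2)\ge ct\qquad\text{for }0<t\le t_0\,.
$$
We have $\partial_ta_t=iXa_t+r_t$ with $r_t=-t^3X^4a/6$, and $\|r_t/a_t\|_{C^1}\le Ct$. By \eqref{eq:J} and \eqref{eq:gauge}, $|\partial_t\Psi(a_t)|\le C\dL$. Finally, we join $a_{t_0}$ to the constant symbol $i$ by a line segment. Along it the imaginary part is bounded from below, so by \eqref{eq:J} $\Psi$ changes by at most $C\dL$. Since $\Psi(i)=0$, the lemma follows.
\end{proof}

\subsection{Localization in momentum}

The next lemma says that absorption in one region of $\T^d$ acts almost independently of absorption elsewhere.

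\begin{lemma}\label{lem:swap}
Let $\alpha,\beta,\beta'\ge0$ be smooth, with $\supp\beta\cap\supp\beta'=\emptyset$. Then
$$
|F(\alpha)+F(\alpha+\beta+\beta')-F(\alpha+\beta)-F(\alpha+\beta')|\le C\dL\,.
$$
\end{lemma}

\begin{proof}
With $a$ from \eqref{eq:a}, consider the matrix symbols
$$
\mathbf a=\diag(a,\,a+i\beta+i\beta')\,,\qquad\mathbf a'=\diag(a+i\beta,\,a+i\beta')\,.
$$
Choose a smooth real function $\theta$ which equals $\pi/2$ on $\supp\beta$ and $0$ on $\supp\beta'$. Let $S=\theta\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $U=e^S$. Off the two supports $\mathbf a=\mathbf a'$ is scalar, so $\mathbf a'=U^*\mathbf aU$ everywhere. In particular the integrals in the definition of $F$ cancel, and we have to show that
$$
|\Theta(\mathbf a_\Lambda)-\Theta(\mathbf a'_\Lambda)|\le C\dL\,.
$$

The operator $M=Pe^{PSP}P$ is unitary on $\ell^2(\Lambda;\mathbb C^2)$. Put $A_1=M^*\mathbf a_\Lambda M$ and $A_2=\mathbf a'_\Lambda$, so that $\Theta(A_1)=\Theta(\mathbf a_\Lambda)$. By \eqref{eq:schur} and the exponential series, $\|\rho^{\pm1}e^{tPSP}\rho^{\mp1}\|\le C$ for $|t|\le1$. Duhamel's formula
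$$
UP-M=\int_0^1e^{(1-t)S}\,QSP\,e^{tPSP}P\,dt
$$
and \eqref{eq:schur} then give $\|\rho^{-1}(UP-M)\rho^{-1}\|\le C$. Consequently
$$
V:=A_2-A_1=(UP-M)^*\mathbf aUP+M^*\mathbf a(UP-M)
$$
satisfies $\pm\re V\le C_1\rho^2$ and $\pm\im V\le C_1\rho^2$.

We claim that for $j=1,2$ and $\tau\in\R$,
\begin{equation}\label{eq:tau}
|\Theta(A_j+\tau\rho^2)-\Theta(A_j)|\le C(1+|\tau|)^{1/2}\dL\,.
\end{equation}
For $j=2$ this follows from Lemma \ref{lem:stab}, \eqref{eq:rho} and $\min\{1,|\tau|\rho^2\}\le|\tau|^{1/2}\rho$. For $j=1$ we use in addition Lemma \ref{lem:theta}(a) and $0\le M\rho^2M^*\le C\rho^2$.

Let $B$ and $Y$ be Hermitian with $\pm B\le C_1\rho^2$ and $0\le Y\le2C_1\rho^2$. Then $\pm(B+\tau Y)\le C(1+|\tau|)\rho^2$. Hence Lemma \ref{lem:theta}(a), (d) and \eqref{eq:tau} imply
$$
|\Theta(A_j+B+iY)-\Theta(A_j)|\le C\dL\int_\R\frac{(1+|\tau|)^{1/2}}{1+\tau^2}\,d\tau\le C\dL\,.
$$
We apply this to both sides of the identity
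$$
A_2+i(C_1\rho^2-\im V)=A_1+\re V+iC_1\rho^2
$$
and obtain the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lattice}]
Since $|b|+|\nabla b|>0$, we can cover $\T^d$ by open sets $O_1,\dots,O_k$ such that $X_jb>0$ on $O_j$ for some operator $X_j$ as in Lemma \ref{lem:chiral}. Let $(\beta_j)$ be a smooth partition of unity with $\supp\beta_j\subset O_j$. Let $\beta_j'\ge0$ be smooth, positive outside $O_j$, and zero near $\supp\beta_j$. Put $\alpha_j=\beta_1+\dots+\beta_j$, so that $\alpha_0=0$ and $\alpha_k=1$. By Lemma \ref{lem:swap},
$$
|F(\alpha_{j-1})-F(\alpha_j)|\le|F(\alpha_{j-1}+\beta_j')|+|F(\alpha_j+\beta'_j)|+C\dL\,.
$$
Lemma \ref{lem:chiral} applies to both terms on the right, and also to $F(1)$. Summing over $j$ gives $|F(0)|\le C\dL$. Together with Lemma \ref{lem:stab} this yields
$$
\Bigl|\Theta(b_\Lambda+w+i\eta)-|\Lambda|\int\arg(b+i\eta)\Bigr|\le C(\dL+\|w\|_1)\,.
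$$
If $b_\Lambda+w$ is invertible, the proposition follows by letting $\eta\to0$. Otherwise we first replace $w$ by $w+\epsilon$ with small $\epsilon>0$, which does not change $n_-$.
\end{proof}

\section{From the lattice to the continuum}\label{sec:cont}

In this section we prove Theorem \ref{thm:bound} and Corollary \ref{cor:geom}. Both $R_\gamma$ and $\cB_\Omega$ are unchanged when $(\Omega,h)$ is replaced by $(\Omega/h,1)$, so we take $h=1$. We write $T=(-\Delta)^s$ on $\R^d$ and $N=\tr(H_\Omega)^0_-$. Put
$$
|\nabla_su|^2(x)=\int_{|z|<1}\frac{|u(x+z)-u(x)|^2}{|z|^{d+2s}}\,dz\quad\text{if }s<1\,,\qquad|\nabla_1u|^2=|\nabla u|^2\,.
$$
By Plancherel's theorem, $\int|\nabla_su|^2$ is comparable to $\int\min\{|\xi|^2,|\xi|^{2s}\}|\hat u|^2$.

By \eqref{eq:AL} and \eqref{eq:mono}, the first inequality in Theorem \ref{thm:bound} needs to be proved only for $\gamma=0$. So we fix $\psi\in\cH^s(\Omega)$ with $0\le\psi\le1$, put $\cE=\cE_1[\psi]$, and show that
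\begin{equation}\label{eq:goal}
|N-L_0^{(1)}|\Omega||\le C\cE\,.
\end{equation}

\subsection{Choice of the lattice}

We have $\|1_\Omega-\psi\|_2^2\le\cE$, and $\|\psi(\cdot+z)-\psi\|_2^2\le4\cE$ for $|z|\le1$. For a difference of characteristic functions the $L^1$-norm is the square of the $L^2$-norm. This proves
\begin{equation}\label{eq:transl}
\|1_\Omega(\cdot+z)-1_\Omega\|_1\le C(1+|z|)\,\cE
\end{equation}
for $|z|\le1$, and then for all $z$ by the triangle inequality. Let $k(x)=(1+|x|)^{-d-2}$. We average over all translates of $\Omega$ by vectors in $[0,1)^d$ and use \eqref{eq:transl}. After a suitable translation, $\Lambda=\Omega\cap\Z^d$ is finite and
\begin{equation}\label{eq:choice}
\dL+\sum_{n\in\Z^d}\int_{\R^d}k(x-n)\,|1_\Omega(x)-1_\Lambda(n)|\,dx\le C\cE\,.
\end{equation}
In particular $||\Lambda|-|\Omega||\le C\cE$.

For real $g\in C_0^\infty(\R^d)$ let $\varphi(x)=(2\pi)^{-d}\int g(\xi)e^{i\xi\cdot x}d\xi$, and define $\Phi:\ell^2(\Z^d)\to L^2(\R^d)$ by
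$$
\Phi c=\sum_nc_n\varphi(\cdot-n)\,.
$$
For a smooth function $m$ on $\R^d$, the operator $\Phi^*m(-i\nabla)\Phi$ is the convolution whose symbol is the $2\pi\Z^d$-periodization of $mg^2$. If $\supp g\subset(-\pi,\pi)^d$, then $\Phi\Phi^*=g(-i\nabla)^2$.

\subsection{Upper bound on $N$}

Fix $0<c_0<2^{2s}-1$. We can choose $g\ge0$, supported in $\{|\xi|<2\}$, such that $g<1$ for $|\xi|>1$ and
$$
|\xi|^{2s}-1\ge c_0(1-g(\xi)^2)\,,
$$
with equality near the unit sphere. Then $b=1-g^2$, viewed as a function on $\T^d$, satisfies the assumption of Proposition \ref{pro:lattice}, and $|\{b<0\}|=L^{(1)}_0$. By the variational principle,
$$
N\le n_-(1-1_\Omega\Phi\Phi^*1_\Omega)=n_-(1-\Phi^*1_\Omega\Phi)\,.
$$
The operator $V=\Phi^*1_\Omega\Phi-P\Phi^*\Phi P$ has the matrix
$$
V(n,n')=\int\overline{\varphi(x-n)}\,\varphi(x-n')\bigl(1_\Omega(x)-1_\Lambda(n)1_\Lambda(n')\bigr)dx\,.
$$
The modulus of the last factor is at most $|1_\Omega(x)-1_\Lambda(n)|+|1_\Omega(x)-1_\Lambda(n')|$. So by \eqref{eq:choice} the function $w(n)=\sum_{n'}|V(n,n')|$ satisfies $\|w\|_1\le C\cE$. Since $V\le w$, Proposition \ref{pro:lattice} gives
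$$
N\le n_-(b_\Lambda-w)+\#\{n\notin\Lambda:\ w(n)>1\}\le L^{(1)}_0|\Omega|+C\cE\,.
$$

\subsection{Lower bound on $N$}

Choose a smooth function $m\ge|\xi|^{2s}-1$, with equality for $|\xi|\ge1/2$ and with $m<0$ for $|\xi|<1$. Let $g\in C_0^\infty((-4,4)^d)$ be positive on $[-\pi,\pi]^d$, and let $b$ be the periodization of $mg^2$. Then $b=mg^2$ for $|\xi|\le2$, and $b>0$ at all points of $[-\pi,\pi]^d$ with $|\xi|>1$. So Proposition \ref{pro:lattice} applies, again with $|\{b<0\}|=L_0^{(1)}$.

For $c\in\ell^2(\Lambda)$ we use the trial function $u=\psi v\in\cH^s(\Omega)$, where $v=\Phi c$. With $\phi=1-\psi$ and $m=m(-i\nabla)$,
$$
(u,(T-1)u)\le(u,mu)=(c,b_\Lambda c)-2\re(mv,\phi v)+(\phi v,m\,\phi v)\,.
$$
Since $\varphi$ and $m\varphi$ are Schwartz functions, the Schwarz inequality gives
$$
|mv(x)|^2+\sup_{|y-x|\le1}\bigl(|v(y)|^2+|\nabla v(y)|^2\bigr)\le C\Sigma(x)\,,\qquad\Sigma(x):=\sum_nk(x-n)|c_n|^2\,.
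$$
Hence $|(mv,\phi v)|\le C\int\phi\,\Sigma$. Moreover, $m(\xi)\le\min\{|\xi|^2,|\xi|^{2s}\}$, and therefore
$$
(\phi v,m\,\phi v)\le C\int|\nabla_s(\phi v)|^2\le C\int\bigl(|\nabla_s\psi|^2+\phi^2\bigr)\Sigma\,.
$$
Thus $(u,(T-1)u)\le(c,(b_\Lambda+w)c)$, with
$$
w(n)=C\int k(x-n)\bigl(\phi+|\nabla_s\psi|^2\bigr)dx\,.
$$
Writing $\phi=(1_\Omega-\psi)+1_{\Omega^c}$ and using \eqref{eq:choice}, we find $\sum_{n\in\Lambda}w(n)\le C\cE$. The map $c\mapsto u$ is injective on any subspace on which $b_\Lambda+w$ is negative definite. So
$$
N\ge n_-(b_\Lambda+w)\ge L^{(1)}_0|\Omega|-C\cE\,.
$$
This completes the proof of \eqref{eq:goal}.

\subsection{Lower bound on $R_1$}

We now prove the second inequality in Theorem \ref{thm:bound}. Let $u_n$ be orthonormal eigenfunctions belonging to the eigenvalues $\lambda_n<1$, let $\Pi$ be the projection onto their span, and put $e_\xi=1_\Omega e^{i\xi\cdot x}$. Then $\|e_\xi\|^2=|\Omega|$ and $\Pi e_\xi=(2\pi)^{d/2}\sum_n\overline{\hat u_n(\xi)}\,u_n$. As in the proof of the Berezin--Li--Yau inequality, Plancherel's theorem gives
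$$
R_1:=R_1(1)=\int_{\R^d}\Bigl((1-|\xi|^{2s})_+\|e_\xi-\Pi e_\xi\|^2+\|(T-1)_+^{1/2}\Pi e_\xi\|^2\Bigr)\frac{d\xi}{(2\pi)^d}\,.
$$
For some $\xi_0$ with $|\xi_0|<1/2$ the integrand is at most $CR_1$. Then $u=\re(e^{-i\xi_0\cdot x}\Pi e_{\xi_0})\in\cH^s(\Omega)$ satisfies
$$
\|u-1_\Omega\|_2^2+\int_{|\xi|>2}|\xi|^{2s}|\hat u|^2d\xi\le CR_1\,.
$$
Let $\chi\in C_0^\infty(\R^d)$ be real and even, with $\chi=1$ for $|\xi|\le2$. Put $v=\chi(-i\nabla)1_\Omega$ and
$$
f=u-v=(1-\chi(-i\nabla))u+\chi(-i\nabla)(u-1_\Omega)\,.
$$
Then $\|\nabla v\|_\infty\le C$ and $\|f\|^2_{H^s}\le CR_1$. The set $G=\{|u-1_\Omega|>1/6\}$ has measure at most $CR_1$.

Define $\psi=\min\{1,(3u-1)_+\}\in\cH^s(\Omega)$. It equals $1_\Omega$ off $G$, so $\int_\Omega(1-\psi)\le CR_1$. If $|z|\,\|\nabla v\|_\infty\le1/6$, then
$$
|\psi(x+z)-\psi(x)|\le3|f(x+z)-f(x)|+C|z|\,1_G(x)\,,
$$
because for $x\notin G$ a change of $u(x)$ by at most $1/6$ does not change $\psi(x)$. The remaining translations with $|z|<1$ are sums of a bounded number of such small ones, so they satisfy $\|\psi(\cdot+z)-\psi\|_2^2\le CR_1$. We conclude that $\int|\nabla_s\psi|^2\le CR_1$. Thus $\cB_\Omega(1)\le CR_1$, and Theorem \ref{thm:bound} is proved. \qed

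\subsection{Proof of Corollary \ref{cor:geom}}

If $\Omega$ is open, take $\psi=\min\{1,\dist(\cdot,\Omega^c)\}$, for which $\cE_1[\psi]\le2|\Omega_{<1}|$. With this choice the trial functions $\psi v$ above lie in $H_0^1(\Omega)$, while the upper bound on $N$ remains true for a smaller form domain. This gives the last claim of the corollary for $\gamma=0$. For $\gamma>0$ it follows from \eqref{eq:AL}, since the same $\psi$ can be used at all larger scales by the inequality $\cE_{h'}\le(h'/h)^2\cE_h$.

Now let $s\le1/2$. We use the covering argument familiar from the boxing inequality. Let $u(x)$ be the proportion of $B(x,1)$ occupied by $\Omega$. Then $\|\nabla u\|_\infty\le C$ and $\|\nabla u\|_1+\|u-1_\Omega\|_1\le C\Per(\Omega)$. So $\psi_0=(2u-1)_+$ satisfies
$$
\int_\Omega(1-\psi_0)+\int|\nabla\psi_0|^2\le C\Per(\Omega)\,.
$$
Let $E$ be the set of points at which $\Omega$ has density zero and $u>1/2$. By continuity, each point of $E$ is the center of a ball of radius less than one, exactly half of which is occupied by $\Omega$. Vitali's lemma selects disjoint balls $B(x_i,r_i)$ among these such that the balls $B(x_i,5r_i)$ cover $E$. By the relative isoperimetric inequality, $\sum r_i^{d-1}\le C\Per(\Omega)$.

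Let $\chi\in C_0^\infty(\R^d)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B(0,5)$. Put $\phi_i=\chi((\cdot-x_i)/r_i)$ and $\phi=\sup_i\phi_i$. Since $|\nabla_s\phi|^2\le\sum|\nabla_s\phi_i|^2$ and $2s\le1$,
$$
\int\phi+\int|\nabla_s\phi|^2\le C\sum_i(r_i^d+r_i^{d-2s})\le C\Per(\Omega)\,.
$$
The function $\psi=\psi_0(1-\phi)$ vanishes a.e. in $\Omega^c$ and satisfies $\cE_1[\psi]\le C\Per(\Omega)$. \qed

\section{Asymptotics of the heat trace}\label{sec:heat}

This section contains the proof of Proposition \ref{pro:heat}. We express $D_\Omega$ through the volume of a random boundary layer. The method goes back to the work of Kac \cite{Kac} and Widom \cite{Wi} on truncated convolution operators.

\subsection{A probabilistic representation}

For a Borel set $E$ and a countable set $K\ni0$ let
$$
V(E,K)=|\{x\in E:\ x+K\not\subset E\}|\,,\qquad\sigma_K(e)=\sup_{z\in K}z\cdot e\,.
$$
Let $(\omega_t)$ be the stable bridge from $0$ to $0$ in time one, observed at dyadic times. Its finite-dimensional densities are $p_1(0)^{-1}\prod_jp_{t_j-t_{j-1}}(x_j-x_{j-1})$. Let $\mathcal K$ be the random countable set of its values.

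\begin{lemma}\label{lem:bridge}
For any $\Omega$ of finite measure, $h^dD_\Omega(h)=p_1(0)\,\E V(\Omega,h\mathcal K)$. For every unit vector $e$, $p_1(0)\,\E\sigma_{\mathcal K}(e)=\kappa_{s,d}<\infty$.
\end{lemma}

\begin{proof}
By scaling we may assume $h=1$. By Kato's version of the Trotter formula \cite{Ka}, the operators $(1_\Omega e^{-T/2n}1_\Omega)^n$ converge strongly to the semigroup at time $1/2$ of the form of $T$ restricted to $\cH^s(\Omega)$, extended by zero to the orthogonal complement of this space. Along $n=2^j$ their kernels are non-negative, square integrable and decreasing. So the convergence holds in Hilbert--Schmidt norm. The squared Hilbert--Schmidt norms are
$$
p_1(0)\,\E\,|\{x:\ x+\omega_{k/2n}\in\Omega\text{ for }0\le k\le2n\}|\,,
$$
and the first claim follows by monotone convergence.

For partial sums $S_k$ of exchangeable integrable random variables, Kac's combinatorial identity \cite{Kac} states that
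$$
\E\max_{0\le k\le n}S_k=\sum_{k=1}^nk^{-1}\,\E(S_k)_+\,.
$$
We apply it to $S_k=\omega_{k/n}\cdot e$. Here $p_1(0)\E(\omega_t\cdot e)_+=m(t)/2$, where $m(t)=\int|x_1|p_tp_{1-t}\,dx=m(1-t)$. For $t\le1/2$ we have $|x|p_{1-t}(x)\le C\min\{|x|,1\}\le C|x|^s$, since $p_1$ is bounded, integrable and radially decreasing. Hence $m(t)\le Ct^{1/2}$, and the Riemann sums converge:
$$
p_1(0)\,\E\sigma_{\mathcal K}(e)=\frac12\int_0^1\frac{m(t)}t\,dt=\frac14\int_0^1\frac{m(t)}{t(1-t)}\,dt=\kappa_{s,d}\,.\qedhere
$$
\end{proof}

In particular, the radius $\sup_{z\in\mathcal K}|z|$ has finite expectation.

\subsection{The volume of the boundary layer}

The following lemma is a variant of results of Chambolle, Lisini and Lussardi \cite{CLL} and of Kiderlen and Rataj \cite{KR}. We give a direct proof. Here $\nu$ is the outer normal, and integrals over $\partial^*\Omega$ are taken with respect to surface measure.

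\begin{lemma}\label{lem:mink}
Let $\Omega$ have finite measure and finite perimeter, and let $K\ni0$ be bounded and countable.

{\rm(a)} If $1_{E_h}\to1_\Omega$ in $L^1$, then $\liminf_{h\to0}h^{-1}V(E_h,hK)\ge\int_{\partial^*\Omega}\sigma_K(\nu)$.

{\rm(b)} If \eqref{eq:M} holds, then $\lim_{h\to0}h^{-1}V(\Omega,hK)=\int_{\partial^*\Omega}\sigma_K(\nu)$.
\end{lemma}

\begin{proof}
(a) Take finitely many $z_j\in K$ and functions $0\le\chi_j\in C^1_0(\R^d)$ with $\sum\chi_j\le1$. Then
$$
V(E_h,hK)\ge\sum_j\int\chi_j(x)\bigl(1_{E_h}(x)-1_{E_h}(x+hz_j)\bigr)dx=\sum_j\int_{E_h}\bigl(\chi_j(x)-\chi_j(x-hz_j)\bigr)dx\,.
$$
After division by $h$, the right side converges to $\int_{\partial^*\Omega}\sum_j\chi_j\,z_j\cdot\nu$. Now take the supremum over all choices of $z_j$ and $\chi_j$.

(b) Let $G\supset K$ be a compact convex body with smooth, positively curved boundary. For large $r$ the function $r|e|-\sigma_G(e)$ is convex and non-negative. So it is the support function of a convex body $G'\ni0$ with $G+G'=\overline{B(0,r)}$. Let $K'\ni0$ be a countable dense subset of $G'$, and put $E_h=\{x:\ x+hG\subset\Omega\}$. The sets whose measures are $V(\Omega,hK)$ and $V(E_h,hK')$ are disjoint, and they consist of points of $\Omega$ at distance at most $rh$ from $\Omega^c$. By \eqref{eq:M} and part (a),
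$$
\limsup_{h\to0}h^{-1}V(\Omega,hK)\le r\Per(\Omega)-\int_{\partial^*\Omega}(r-\sigma_G(\nu))=\int_{\partial^*\Omega}\sigma_G(\nu)\,.
$$
Let $G$ approach the closed convex hull of $K$, and combine the result with (a).
\end{proof}

\subsection{Proof of Proposition \ref{pro:heat}}

Assume first that \eqref{eq:M} holds, with $s$ arbitrary. Then $|\Omega_{<r}|\le C_\Omega r$ for all $r>0$, so $h^{-1}V(\Omega,h\mathcal K)\le C_\Omega\sup_{z\in\mathcal K}|z|$. The claim follows from Lemmas \ref{lem:bridge} and \ref{lem:mink}(b) by dominated convergence.

Now let $s\le1/2$ and $\Per(\Omega)<\infty$. Lemma \ref{lem:mink}(a) and Fatou's lemma give
$$
\liminf_{h\to0}h^{d-1}D_\Omega(h)\ge\kappa_{s,d}\Per(\Omega)\,.
$$
For the opposite inequality we use that, by \eqref{eq:DB}, Corollary \ref{cor:geom} and Lemma \ref{lem:bridge},
\begin{equation}\label{eq:per1}
\E V(E,h\mathcal K)\le Ch\Per(E)\qquad\text{whenever }|E|<\infty\,.
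\end{equation}
We also need
\begin{equation}\label{eq:per2}
\E V(E^c,h\mathcal K)\le Ch\Per(E)\qquad\text{whenever }E\text{ is bounded}\,.
\end{equation}
To see this, take a cube $Q_0\supset E$. Form a large cube from $n^d$ translates of $Q_0$, and remove the corresponding translates of $E$. The resulting set has perimeter at most $n^d\Per(E)+O(n^{d-1})$. We apply \eqref{eq:per1} to it, divide by $n^d$, and let $n\to\infty$. This gives
$$
\E\,|\{x\in Q_0\setminus E:\ (x+h\mathcal K)\cap E\ne\emptyset\}|\le Ch\Per(E)\,,
$$
and \eqref{eq:per2} follows as $Q_0$ increases to $\R^d$.

By a theorem of Quentin de Gromard \cite{QG}, a set of finite perimeter can be approximated in the norm of $BV$ by open sets with $C^1$ boundary. Given $\epsilon>0$, we take such a set and intersect it with a large ball. We choose the radius so that the part cut off has small measure and perimeter, and so that the two boundaries meet in a set of surface measure zero. This yields a bounded open set $\Omega'$ with $\|1_\Omega-1_{\Omega'}\|_{BV}<\epsilon$. It satisfies \eqref{eq:M} by the criterion stated after that condition.

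Let $E_1=\Omega\setminus\Omega'$ and $E_2=\Omega'\setminus\Omega$. By the coarea formula, $\Per(E_1)+\Per(E_2)<\epsilon$. Suppose that $x\in\Omega$ and $x+z\notin\Omega$. Then the step from $x$ to $x+z$ leaves $E_1$, or leaves $\Omega'$, or enters $E_2$. Therefore
$$
V(\Omega,h\mathcal K)\le V(E_1,h\mathcal K)+V(\Omega',h\mathcal K)+V(E_2^c,h\mathcal K)\,.
$$
By \eqref{eq:per1}, \eqref{eq:per2} and the first part of the proof,
$$
\limsup_{h\to0}h^{d-1}D_\Omega(h)\le\kappa_{s,d}\Per(\Omega')+C\epsilon\le\kappa_{s,d}\Per(\Omega)+C\epsilon\,.
$$
Since $\epsilon$ is arbitrary, the proof is complete. \qed

\section{Discussion of the assumptions}\label{sec:disc}

We first prove Proposition \ref{pro:sharp}. The example in part (b) is modeled on the crushed ice problem of Rauch and Taylor \cite{RT}.

\begin{proof}[Proof of Proposition \ref{pro:sharp}]
Suppose that $R_\gamma(h)=O(h^{-\theta})$ as $h\to0+$, with $0\le\theta\le d$. Then such a bound holds for all $h>0$, because the Riesz mean vanishes for large $h$. By \eqref{eq:Laplace} and \eqref{eq:DB},
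\begin{equation}\label{eq:conv}
\cB_\Omega(h)=O(h^{-\theta})\,.
\end{equation}

(a) After scaling, \eqref{eq:transl} gives $\|1_\Omega(\cdot+z)-1_\Omega\|_1\le C|z|^d\cB_\Omega(|z|)$. By \eqref{eq:conv} with $\theta=d-1$ this is $O(|z|)$, which means that $\Omega$ has finite perimeter.

(b) Let $Q_k$ be disjoint closed cubes in an open ball of volume one, accumulating only at one boundary point. Put $h_k=|Q_k|^k$. Divide $Q_k$ into cells of a small side length $\ell_k$. From each cell remove the concentric closed ball of radius $r_k$, where $r_k^{d-1}=\ell_k^d$. What remains of the ball is an open set $\Omega$. It has finite perimeter, since the holes in $Q_k$ contribute $C|Q_k|$. As $s>1/2$, we can take $\ell_k$ so small that
$$
\sqrt d\,\ell_k\le h_k\,,\qquad\ell_k^{2s-1}\le h_k^{2s}\,,\qquad|Q_k\cap\Omega|\ge|Q_k|/2\,.
$$
Let $\psi\in\cH^s(\Omega)$ with $0\le\psi\le1$. It vanishes on the hole in each cell $Q$ of $Q_k$. The Sobolev--Poincar\'e inequality with exponent $2d/(d-1)$ therefore gives
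$$
\int_Q\psi^2\le C(\ell_k/r_k)^{d-1}\ell_k^{2s}\,[\psi]^2_{H^s(Q)}=C\ell_k^{2s-1}[\psi]_{H^s(Q)}^2\,,
$$
where $[\,\cdot\,]_{H^s(Q)}$ is the usual seminorm. The cells have diameter at most $h_k$, so the squared seminorms sum to at most $Ch_k^{-2s}\cE_{h_k}[\psi]$. Hence
$$
\tfrac12|Q_k|\le2\int_{Q_k\cap\Omega}(1-\psi)^2+2\int_{Q_k}\psi^2\le C\cE_{h_k}[\psi]\,.
$$
Thus $\cB_\Omega(h_k)\ge C^{-1}h_k^{-d+1/k}$, and \eqref{eq:conv} fails for every $\theta<d$.
\end{proof}

\begin{remark}
For $s>1/2$ we do not claim that \eqref{eq:M} is necessary. There is, however, an exact criterion, valid for every $s$ and every $\Omega$ of finite measure. The limit of $h^{d-1}R_\gamma(h)$ as $h\to0+$ exists and is finite for one $\gamma>0$, or equivalently for all, if and only if the same is true of $h^{d-1}D_\Omega(h)$. One direction follows from \eqref{eq:Laplace} by dominated convergence. For the other, \eqref{eq:DB} and Theorem \ref{thm:bound} show that $h^{d-1}R_0(h)$ is bounded, and the proof of Theorem \ref{thm:main} applies.
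\end{remark}

\begin{remark}\label{rem:rate}
For $C^{1,\alpha}$ domains and $s<1$, \cite{FG} proves \eqref{eq:main} for $\gamma=1$ with an error $O(h^{1-d+\epsilon})$, for an explicit $\epsilon\in(0,1)$. Combined with \eqref{eq:main0}, this gives the error $O(h^{1-d+\gamma\epsilon})$ for $0<\gamma<1$. Indeed, in the notation of the proof of Theorem \ref{thm:main}, the function $\mu^q(r_h(\mu)-L_0^{(2)}\Per(\Omega))$ is bounded on $(0,1)$, and its primitive is $O(h^\epsilon)$ there. It suffices to split the integral in \eqref{eq:AL} at $\mu=1-h^\epsilon$ and to integrate by parts on $(0,1-h^\epsilon)$.
\end{remark}

\end{document}
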